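\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}
\setlist{itemsep=2pt,topsep=4pt}
\title{Depth-Three Majority Circuits for Parity\\Need $n^{3/2-o(1)}$ Wires}
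\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Paturi and Saks showed that the parity of $n$ bits has depth-three
majority circuits with $O(n^{3/2})$ wires. We prove that
$n^{3/2-o(1)}$ wires are necessary. The bound allows arbitrary real
weights in both hidden layers, as long as the output gate has integer
weights of size $2^{n^{o(1)}}$. For these circuits it improves the
exponent $61/48$ of Zhou and Li to the optimal value.

We make each gate of the second layer ignore a few variables, using
different variables for different gates. Our main tool assigns to any
$m$ threshold gates a set of $mn^{o(1)}$ exceptional coordinates, so
that at some input no gate is sensitive to any other coordinate. This
set grows monotonically with the family of gates, so it can be used
even when the gates are chosen after the variables that must stay
free. A randomized rounding with a smooth density then gives a
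distribution under which no second-layer gate correlates with parity.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}
A threshold gate with weights $w\in\R^k$ and threshold $\theta$ maps
$z\in\{\pm1\}^k$ to $\sgn(\ip wz-\theta)$, where $\sgn(0)=1$. A
threshold circuit is an acyclic network of such gates, and its wires
are its connections of nonzero weight. In a \emph{majority circuit}
all weights are $\pm1$, and parallel wires are allowed. We ask how many
wires a circuit of fixed depth needs to compute the parity function
\[
 \chi(x)=x_1x_2\cdots x_n,\qquad x\in\{\pm1\}^n .
\]
Parity is the standard test case for wire lower bounds at constant
depth. The exponents matter: Chen and Tell~\cite{CT} showed that bounds
of the form $n^{1+c^{-d}}$ at depth $d$, for every $c>1$ and suitable
$\mathsf{NC}^1$-complete problems, would separate $\mathsf{TC}^0$ from
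$\mathsf{NC}^1$.

Beame, Brisson, and Ladner~\cite{BBL} computed parity in depth $d$ with
$n^{1+\exp(-\Omega(d))}$ wires. Paturi and Saks~\cite{PS} gave majority
circuits with $O(n^2)$ wires at depth two, $O(n^{3/2})$ wires at depth
three and $O(n^{5/4})$ wires at depth four; see
\cite[Proposition~A.1]{ZL} for a recent account. Using rational
approximation, they also proved that their depth-two bound is optimal
for majority circuits up to logarithmic factors. Impagliazzo, Paturi,
and Saks~\cite{IPS} proved superlinear lower bounds at every constant
depth and for arbitrary weights, by random restrictions. At depth three
their bound is $\Omega(n^{7/6})$.

Recent progress comes from the problem of slicing all edges of the cube
by hyperplanes. O'Neil's lower bound of $\Omega(\sqrt n)$
hyperplanes~\cite{ONeil} was improved by Yehuda and
Yehudayoff~\cite{YY}, Klein~\cite{Klein}, and Sauermann and
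Xu~\cite{SX}, and then to $n^{1-o(1)}$ by Xie~\cite{Xie} and
$\Omega(n/\log n)$ by Wang and Zhang~\cite{WZ}. Zhou and Li~\cite{ZL}
adapted Klein's method to sparse layers of a circuit. Up to logarithmic
factors they obtained $n^{61/48}$ wires at depth three and $n^{19/17}$
at depth four, again for arbitrary weights. They also showed that the
exponents of Paturi and Saks would follow from a hypothetical stronger
restriction lemma. To our knowledge, the correct exponent was not known
at any depth above two, even for majority circuits.

\subsection{Our result}\label{sec:result}
If the output gate of a circuit has integer weights, we call the sum of
their absolute values the \emph{output weight}.

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$ and let $n$ be sufficiently large. A depth-three
threshold circuit of output weight $H$ that computes the parity of $n$
bits has at least
\[
 \frac{n^{3/2-\varepsilon}}{\log^{9/2}(nH)}
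\]
wires. All gates other than the output may have arbitrary real weights.
\end{theorem}

In a majority circuit, $H$ is at most the number of wires. Together
with~\cite{PS}, the theorem therefore shows that the least number of
wires in a depth-three majority circuit for parity is $n^{3/2+o(1)}$.
The same is true for all depth-three threshold circuits with
$H\le2^{n^{o(1)}}$. We do not obtain the bound for unrestricted output
weights, which are allowed in~\cite{IPS,ZL}.

\paragraph{Model of computation.}
The depth of a circuit is the largest number of gates on a path from an
input to the output. Fan-in and fan-out are unbounded, and wires may
skip layers.

\subsection{Overview of the proof}\label{sec:overview}
A function that ignores one variable is uncorrelated with parity, and
different functions may ignore different variables. Suppose that a
layered circuit has $\delta n$ wires, with $\delta$ polynomially
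smaller than $\sqrt n$. We omit factors $n^{o(1)}$ in this sketch.

\paragraph{Sharing out the second layer.}
We keep about $\sqrt n$ random variables free and assign every
second-layer gate to a few of them. The gates assigned to one free
variable read about $\delta\sqrt n\ll n$ first-layer gates. We want to
fix the other variables so that none of these first-layer gates depends
on that free variable. Slicing bounds suggest that this is possible for
a single variable. The difficulty is to do it for all free variables at
once. The gates to be made constant are selected by the free variables,
and a general slicing argument may fail in exactly those directions.

\paragraph{A monotone exceptional set.}
Theorem~\ref{thm:exc} attaches to every family $\cA$ of gates a set
$D(\cA)$ of about $|\cA|$ coordinates. At some input, all gates of
$\cA$ are insensitive to all other coordinates. Moreover, $D(\cA)$ can
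only grow when gates are added. For each free variable, the family that
we need is contained in a family of far fewer than $n$ gates which is
\emph{independent} of that variable. So the variable is unlikely to be
exceptional. This leave-one-out step is in the spirit of Clarkson's
sampling argument for linear programming~\cite{Clarkson}.

\paragraph{Constructing the set.}
We use a matrix normalization from Xie's proof~\cite[Section~3]{Xie},
which is related to the one in Ball's plank theorem~\cite{Ball}. It
gives a positive definite matrix $B$, and we delete the coordinates
where $B$ has a large diagonal entry. This rule is monotone and does
not involve the thresholds. Afterwards we must find a point of the
solid cube far from all the hyperplanes, \emph{without deleting any
further coordinate}. For this we prove a version of Bang's
lemma~\cite{Bang} that bounds every coordinate of the point.

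\paragraph{Smooth rounding.}
A few second-layer gates lose their assigned variables. We apply the
construction again and make these gates constant with high probability.
The resulting distribution is not uniform on a subcube, so it is no
longer clear that ignoring variables removes the correlation with
parity. We design the rounding so that its density is analytic and
changes slowly in many variables. Cauchy's estimate then shows that a
function ignoring $t$ variables has correlation $2^{-\Omega(t)}$ with
parity. An output gate of small weight cannot recover parity from such
functions.

\subsection{Organization}\label{sec:org}
Section~\ref{sec:prelim} sets up notation and recalls standard
inequalities. Sections~\ref{sec:norm}, \ref{sec:bang}
and~\ref{sec:round} prove three independent tools, and
Section~\ref{sec:exc} combines them. Circuits appear only in
Section~\ref{sec:circ}, which proves Theorem~\ref{thm:main}.
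Section~\ref{sec:disc} describes where the method stops.
Figure~\ref{fig:deps} gives the dependencies.

\begin{figure}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\hline
Section & Main results & Uses Sections\\
\hline
\ref{sec:norm} Monotone normalization & Proposition~\ref{prop:light} & \ref{sec:prelim}\\
\ref{sec:bang} Bang's lemma with bounded coordinates & Proposition~\ref{prop:bang} & \ref{sec:prelim}\\
\ref{sec:round} Smooth rounding & Proposition~\ref{prop:round} & \ref{sec:prelim}\\
\ref{sec:exc} Exceptional coordinates & Theorem~\ref{thm:exc} & \ref{sec:prelim}--\ref{sec:round}\\
\ref{sec:circ} Circuits for parity & Theorem~\ref{thm:main}, Corollary~\ref{cor:depth} & \ref{sec:prelim}, \ref{sec:exc}\\
\hline
\end{tabular}
\caption{How the sections depend on one another.}
\label{fig:deps}
\end{figure}

\paragraph{Further results.}
Under the same assumption $H\le2^{n^{o(1)}}$, Corollary~\ref{cor:depth}
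gives the exponent $1+1/(3\cdot2^{d-3}-1)$ at every fixed depth
$d\ge3$. At depth four this is $6/5$.

\section{Preliminaries}\label{sec:prelim}
This section contains the notation (Subsection~\ref{sec:notation}) and
the known inequalities (Subsection~\ref{sec:ineq}) on which the proof
relies.

\subsection{Notation and conventions}\label{sec:notation}
\paragraph{Notation.}
For a vector $w$, we write $|w|$ for its Euclidean norm and $w_F$ for
its restriction to a set $F$ of coordinates. The $e_i$ are the standard
basis vectors. For a matrix $B$, the principal submatrix on $F$ is
$B[F]$, the operator norm is $\|B\|$, and $\preceq$ is the positive
semidefinite order. On any cube $\{\pm1\}^X$, the function $\chi$ is
the product of all coordinates. A function \emph{ignores} a set of
coordinates if it depends on none of them. Sizes and inclusions of
multisets take multiplicities into account.

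\paragraph{Conventions.}
We assume $0<\varepsilon\le1$, and $n$ is always sufficiently large in
terms of $\varepsilon$. The symbol $\polylog n$ stands for a factor at
most $\log^Cn$, where $C$ depends only on $\varepsilon$. Logarithms
without a base are natural.

\subsection{Matrix and tail inequalities}\label{sec:ineq}
On positive definite matrices, the square root preserves $\preceq$ and
the inverse reverses it. If $B$ is positive definite, then
\begin{equation}\label{eq:sub}
 B[F]^2\preceq(B^2)[F],\qquad
 w_F^\top B[F]^{-1}w_F\le w^\top B^{-1}w .
\end{equation}
The first inequality follows by block multiplication, and the second
from $w^\top B^{-1}w=\max_u(2\ip wu-u^\top Bu)$. In particular,
\begin{equation}\label{eq:entry}
 \tr B[F]^{-1}\le\tr B^{-1},\qquad w_i^2\le B_{ii}\,w^\top B^{-1}w .
\end{equation}

Let $S$ be the sum of finitely many martingale differences. Suppose
that they are conditionally Gaussian, with conditional variances that
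always sum to at most $V$. Alternatively, suppose that they are
$a_i\xi_i$, where the $a_i$ are fixed, $\sum a_i^2\le V$, and each
$\xi_i$ conditionally lies in an interval of length two. In both cases
the usual exponential moment bound gives
\begin{equation}\label{eq:tail}
 \Pr(|S|>s\sqrt V)\le2e^{-s^2/2}\qquad(s\ge0).
\end{equation}

We also use the matrix Chernoff bounds~\cite[Theorem~1.1]{Tropp}. Let
$Y$ be a sum of independent positive semidefinite matrices of order at
most $n$, each of norm at most $\rho$. If $aI\preceq\E Y\preceq bI$,
then
\begin{equation}\label{eq:chernoff}
 \Pr\bigl(Y\not\succeq\tfrac a2I\bigr)\le ne^{-a/(8\rho)},\qquad
 \Pr(Y\not\preceq6bI)\le n2^{-6b/\rho}.
\end{equation}
In the scalar case, a binomial variable of mean at least $a$ is smaller
than $a/2$ with probability at most $e^{-a/8}$.

\section{A monotone normalization}\label{sec:norm}
This section attaches to a family of vectors a large set of coordinates
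and a matrix with small diagonal on that set
(Proposition~\ref{prop:light}). Section~\ref{sec:exc} uses it to define
the exceptional set. The potential below, its decrease when a
coordinate is deleted, and the monotonicity of the multipliers
$\lambda_u$ are from Xie~\cite[Section~3]{Xie}. We need in addition
that the resulting set of coordinates is monotone in the family.

Let $X$ be a set of at most $n$ coordinates, let $\cU$ be a finite
multiset of vectors in $[-1,1]^X$, and put $\eta=n^{-3}$. For
$F\subseteq X$ and a positive definite matrix $B$ on $\R^F$, define
\[
 \Psi_F(B)=\tr B+\eta^2\tr B^{-1}
   +\sum_{u\in\cU}\log\bigl(1+u_F^\top B^{-1}u_F/\eta\bigr).
\]
This function is nonnegative. It tends to infinity when an eigenvalue
of $B$ tends to zero or to infinity, so it has a minimizer. Setting the
derivative to zero shows that every minimizer satisfies
\begin{equation}\label{eq:fixed}
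 B^2=\eta^2I+\sum_{u\in\cU}\lambda_uu_Fu_F^\top,\qquad
 \lambda_u=\frac1{\eta+u_F^\top B^{-1}u_F}.
\end{equation}

\begin{lemma}[Comparison]\label{lem:compare}
Let $\cU\subseteq\cU'$ and $F'\subseteq F$. If $B$ solves
\eqref{eq:fixed} for $(\cU,F)$ and $B'$ solves it for $(\cU',F')$, then
$B[F']\preceq B'$.
\end{lemma}
\begin{proof}
Let $\lambda$ and $\lambda'$ be the two families of multipliers, and
let $c\ge1$ be least such that $\lambda_u\le c\lambda'_u$ for all
$u\in\cU$. By \eqref{eq:sub} and \eqref{eq:fixed},
$B[F']^2\preceq(B^2)[F']\preceq c(B')^2$. Hence
$B[F']\preceq\sqrt c\,B'$. Using \eqref{eq:sub} again,
\[
 \frac1{\lambda_u}\ge\eta+u_{F'}^\top B[F']^{-1}u_{F'}
 \ge\eta+\frac{u_{F'}^\top(B')^{-1}u_{F'}}{\sqrt c}
 \ge\frac1{\sqrt c\,\lambda'_u}.
\]
The minimality of $c$ gives $c\le\sqrt c$, so $c=1$.
\end{proof}

In particular the minimizer is unique. We denote it by $B(\cU,F)$. Fix
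$\tau\ge\eta$, and call $F$ \emph{light for} $\cU$ if every diagonal
entry of $B(\cU,F)$ is at most $\tau$. The empty set is light.

\begin{proposition}\label{prop:light}
There is a set $F(\cU)$ that is light for $\cU$ and contains every
other such set. It satisfies
\[
 |X\setminus F(\cU)|\le\frac{8|\cU|\log n}{\tau},
 \qquad\text{and}\qquad
 F(\cU')\subseteq F(\cU)\ \text{ if }\ \cU\subseteq\cU'.
\]
\end{proposition}
\begin{proof}
Start with $F=X$. While some $i\in F$ has $B(\cU,F)_{ii}>\tau$, delete
it. Let $F(\cU)$ be the final set.

Suppose that $F'$ is light for some $\cU'\supseteq\cU$. As long as
$F'\subseteq F$, Lemma~\ref{lem:compare} gives
$B(\cU,F)_{ii}\le B(\cU',F')_{ii}\le\tau$ for all $i\in F'$. So no
element of $F'$ is ever deleted. This proves both maximality and
monotonicity.

If $\cU$ is empty, then $B(\cU,X)=\eta I$ and nothing is deleted.
Otherwise,
\[
 \min\Psi_X\le\Psi_X(\eta I)\le2\eta n+|\cU|\log(1+n^7)
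 \le8|\cU|\log n .
\]
When $i$ is deleted, use $B[F\setminus\{i\}]$ as a candidate for the
new minimum, where $B=B(\cU,F)$. Its trace is smaller by $B_{ii}>\tau$,
and no other term increases, by \eqref{eq:sub} and \eqref{eq:entry}.
Thus each deletion lowers the minimum by more than $\tau$.
\end{proof}

\section{Bang's lemma with bounded coordinates}\label{sec:bang}
Bang's lemma~\cite{Bang} finds a point at distance at least one from
given hyperplanes, as a signed sum of their unit normals. A single
coordinate of that sum can be large. This section finds a point that
also obeys bounds in a prescribed list of directions.
Section~\ref{sec:exc} uses these bounds to stay inside the cube.

\begin{proposition}\label{prop:bang}
Let $v_1,\ldots,v_m$ be unit vectors in a Euclidean space, with
$m\le n^3$. Let $M$ be positive definite with
$\sum_jv_jv_j^\top\preceq M\preceq nI$. For any reals
$b_1,\ldots,b_m$ and any list of at most $n$ test vectors, there is a
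point $y$ such that
\[
 |\ip{v_j}y-b_j|\ge1\quad\text{for all }j,\qquad
 |\ip ay|\le n^\varepsilon|Ma|\quad\text{for all test vectors }a.
\]
\end{proposition}

Write $h_j(y)=\ip{v_j}y-b_j$. We move the point by Gaussian steps built
from the normals of nearby hyperplanes. Random perturbations along
normals are used in~\cite{Klein,SX,Xie}. Here they are repeated until
no bad configuration remains, as in the resampling algorithm of Moser
and Tardos~\cite{MT}.

\subsection{Leaving dense clusters}
The next lemma reaches a point where the nearby hyperplanes contain no
cluster of strongly correlated normals.

\begin{lemma}\label{lem:stage}
Let $E$ be a subspace, and let some of the indices be divided into at
most $c$ disjoint classes, where $c\ge1$. Give each class a subspace
$U\subseteq E$, and for $j$ in the class let $z_j$ be the projection of
$v_j$ onto $U$. Suppose that $\sum_jz_jz_j^\top\preceq LI$ within each
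class. Let $R>0$ and $0<\beta\le L$, and put $\gamma=cL/\beta$. For any
point $y_0$ and any list of at most $2n^3$ test vectors, there is
$y\in y_0+E$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $J$ is a nonempty subset of one class and $|h_j(y)|\le R$ for
all $j\in J$, then some $j\in J$ has
$\sum_{l\in J}\ip{z_j}{z_l}^2<\beta$.
\item Every test vector $a$ satisfies
$|\ip a{y-y_0}|\le\gamma R\,|a_E|\log^2n$, where $a_E$ is its
projection onto $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $q=\lceil\log_2(4n^3)\rceil$ and $N=\lceil25q^2\gamma\rceil$. Start
at $y_0$. While some set $J$ violates (a), choose one by a fixed rule
and add
\[
 \frac{4R}{\sqrt\beta}\sum_{l\in J}g_lz_l
\]
to the point, where the $g_l$ are fresh independent standard Gaussians.
We say that this step \emph{uses} the indices in $J$. We also stop as
soon as an index has been used $N$ times. The process has at most $mN$
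steps. The sum of their conditional covariance matrices is supported on
$E$ and has norm at most
\[
 V=\frac{16R^2}\beta\,NcL=16R^2N\gamma .
\]

Fix $j$. The value of $h_j$ is a martingale, so no step decreases
$|h_j|$ in conditional expectation. Consider a step that uses $j$.
Before it, $|h_j|\le R$. Since $\ip{v_j}{z_l}=\ip{z_j}{z_l}$ within a
class, the step adds to $h_j$ a centered Gaussian of standard deviation
at least $4R$. It therefore increases $|h_j|$ in conditional
expectation by at least $4R\sqrt{2/\pi}-R\ge2R$. On the other hand,
given any history, the expected total future increase of $|h_j|$ is at
most $\sqrt V$. So the conditional expected number of future uses of
$j$ is at most $\sqrt V/(2R)=2\sqrt{N\gamma}$.

By Markov's inequality, given any history, the probability of at least
$\lceil4\sqrt{N\gamma}\rceil$ further uses is at most $1/2$. We have
$q\lceil4\sqrt{N\gamma}\rceil\le5q\sqrt{N\gamma}\le N$. Hence $j$ is
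used $N$ times with probability at most $2^{-q}$. With probability at
least $3/4$ this happens for no index, and the final point
satisfies~(a).

By \eqref{eq:tail}, with probability at least $3/4$ all test vectors
satisfy $|\ip a{y-y_0}|\le|a_E|\sqrt{8V\log n}$. Since
$\sqrt V=O(\gamma R\log n)$, this gives~(b).
\end{proof}

\subsection{Descending through the spectrum}
\begin{proof}[Proof of Proposition~\ref{prop:bang}]
We apply Lemma~\ref{lem:stage} a bounded number of times, with shorter
and shorter moves. Long moves are made only in directions where $M$ is
large.

\paragraph{Step 1: bands and parameters.}
Put $\kappa=\lceil2/\varepsilon\rceil$ and $K=n^{1/\kappa}$. For
$0\le k\le\kappa$, let $E_k$ be spanned by the eigenvectors of $M$ with
eigenvalues in $(K^{k-1},K^k]$, and let $E_{\ge k}=\sum_{l\ge k}E_l$.
From $v_jv_j^\top\preceq M$ we get $v_j^\top M^{-1}v_j\le1$. So the
component of $v_j$ orthogonal to $E_{\ge0}$ has squared norm at most
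$1/K\le1/2$. Assign to each $j$ a \emph{level} $k$ such that the
projection of $v_j$ onto $E_k$ has squared norm at least
$1/(2\kappa+2)$.

Define
\[
 \alpha_k=\frac{2^{k-\kappa}}{2\kappa+2},\qquad
 \beta_0=\alpha_0^2,\qquad
 \beta_k=\frac{\alpha_kK^{k-1}}8\quad(k\ge1).
\]
Let $c_\kappa=1$ and $c_{k-1}=\lceil4\log_2n\rceil c_k+1$. Finally put
\[
 \gamma_k=\frac{c_kK^k}{\beta_k},\qquad
 R_k=1+\sum_{l<k}\rho_l,\qquad \rho_k=\gamma_kR_k\log^2n .
\]
Then $\gamma_0\le\polylog n$, and $\gamma_k\le K\polylog n$ for
$k\ge1$. By induction, $\rho_k\le K^k\polylog n$.

\paragraph{Step 2: the stages.}
Start at $y=0$ and run stages $k=\kappa,\ldots,0$. An index becomes
\emph{active} at the stage equal to its level, and stays active until
it is retired. We maintain the following invariant at the start of
stage $k$. The active indices form at most $c_k$ classes. Each class
has a subspace $U\subseteq E_{\ge k}$, and the projections $z_j$ of its
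vectors onto $U$ satisfy
\begin{equation}\label{eq:invariant}
 |z_j|^2\ge\alpha_k,\qquad \sum_jz_jz_j^\top\preceq K^kI .
\end{equation}
The indices of level $k$ enter as one class with $U=E_k$. They satisfy
\eqref{eq:invariant} because $\sum_jv_jv_j^\top\preceq M$.

In stage $k$, move the point by Lemma~\ref{lem:stage} with
$E=E_{\ge k}$ and parameters $c_k,K^k,R_k,\beta_k$. As test vectors,
use the given ones and all the $v_j$. Then retire every active index
with $|h_j(y)|>R_k$.

\paragraph{Step 3: restoring the invariant.}
Let $k\ge1$, and let $J$ be a nonempty set of indices that remain
active in one class, with subspace $U$. By Lemma~\ref{lem:stage}(a),
we can list $J$ so that for each $j$, the sum of $\ip{z_j}{z_l}^2$ over
$l=j$ and all later $l$ is less than $\beta_k$. Thus the matrix
$Z=\sum_{l\in J}z_lz_l^\top$ satisfies
\[
 \sum_{j\in J}z_j^\top Zz_j=\sum_{j,l\in J}\ip{z_j}{z_l}^2
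 <2\beta_k|J| .
\]
At least half of the $j\in J$ have $z_j^\top Zz_j\le4\beta_k$. Make
them a new class. Its subspace $U'$ is spanned by the eigenvectors of
$Z$ in $U$ with eigenvalue at most $K^{k-1}$. Projecting such a $z_j$
onto $U'$ lowers its squared norm by at most
$4\beta_k/K^{k-1}=\alpha_k/2$. So the new class satisfies
\eqref{eq:invariant} with $k-1$ in place of $k$.

Apply this first to all remaining active indices of the class, and then
repeatedly to those left over. Each class splits into at most
$\lceil4\log_2n\rceil$ new ones. With the entering class of level
$k-1$, there are at most $c_{k-1}$ classes.

\paragraph{Step 4: the final point.}
In stage $0$, every active index has $\ip{z_j}{z_j}^2\ge\beta_0$.
Lemma~\ref{lem:stage}(a), applied to single indices, shows that all of
them are retired. If $j$ is retired in stage $k$, the later stages
change $h_j$ by at most $\sum_{l<k}\rho_l=R_k-1$. Hence $|h_j(y)|\ge1$
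at the end, for every $j$.

The projection of a test vector $a$ onto $E_{\ge k}$ has norm at most
$K^{1-k}|Ma|$. Therefore
\[
 |\ip ay|\le\sum_{k=0}^\kappa\rho_kK^{1-k}|Ma|
 \le K|Ma|\polylog n\le n^\varepsilon|Ma| .\qedhere
\]
\end{proof}

\section{Rounding with a smooth density}\label{sec:round}
This section rounds a fractional point to a random vertex. An error
bound as in part~(a) below also follows from Banaszczyk's
theorem~\cite{Ban}; see \cite[Lemma~2]{Xie}. Section~\ref{sec:exc}
needs part~(b) for the same random vertex, so we construct its law
directly. As in the self-balancing walk of Alweiss, Liu, and
Sawhney~\cite{ALS}, later signs are biased against the error made so
far.

\begin{proposition}\label{prop:round}
There is an absolute constant $c_0>0$ with the following property. Let
$|F|\le n$, let $t\ge\log_2n$ be an integer, and let $B$ be positive
definite on $\R^F$ with all $B_{ii}\le\tau\le c_0t^{-3}$. Let
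$y\in[-1/5,1/5]^F$. Suppose we are given at most $n^3$ vectors
$w\in\R^F$, and a family $\cT$ of at most $n^2$ subsets of $F$, each of
size at least $40t$. Then there is a random $x\in\{\pm1\}^F$ such that:
\begin{enumerate}[label=(\alph*)]
\item with probability at least $1-2^{-t}$, all the given vectors
satisfy $|\ip w{x-y}|\le103\,t\sqrt{w^\top B^{-1}w}$;
\item $|\E\,\chi(x)g(x)|\le2^{-t}$ for every
$g\colon\{\pm1\}^F\to[-1,1]$ that ignores some member of $\cT$.
\end{enumerate}
\end{proposition}
\begin{proof}
We round the coordinates in pools of geometrically decreasing size.
Pool $k$ cancels the accumulated error in the eigenspaces of $B$ with
eigenvalue at least $2^k$.

\paragraph{Step 1: choosing the pools.}
Put $\kappa=\lceil\log_2n\rceil\le t$. Let $\Pi_k$ be the spectral
projection of $B$ for the eigenvalues at least $2^k$. Then
$(\Pi_k)_{ii}\le2^{-k}\tau$, and $\Pi_k=0$ for $k\ge\kappa$ because
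$\|B\|\le\tr B<n$. Let $B_k$ be obtained from $B$ by lowering every
eigenvalue above $2^{k+1}$ to $2^{k+1}$.

Place the coordinates independently into pools $P_0,\ldots,P_\kappa$.
Pool $k<\kappa$ is chosen with probability $2^{-k-1}$, and pool
$\kappa$ with probability $2^{-\kappa}$. Let $S_k$ be the coordinate
projection onto $P_k$. We claim that, with positive probability, all
$0\le k\le\kappa$, $u\in\R^F$ and $T\in\cT$ satisfy
\begin{equation}\label{eq:pools}
 \Pi_kS_k\Pi_k\succeq2^{-k-2}\Pi_k,\qquad
 |S_ku|^2\le12\,u^\top B_k^{-1}u,\qquad |T\cap P_0|\ge10t .
\end{equation}
For the first condition, apply \eqref{eq:chernoff} on the range of
$\Pi_k$, with $a=2^{-k-1}$ and $\rho=2^{-k}\tau$. For the second, apply
it to $B_k^{1/2}S_kB_k^{1/2}$, with $b=2$ and $\rho=\tau$. For each
$k$, each of these fails with probability at most $ne^{-1/(16\tau)}$.
The third condition fails for some $T$ with probability at most
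$n^2e^{-5t/2}$. The total is less than one. Fix pools
satisfying~\eqref{eq:pools}.

For $1\le k\le\kappa$, let $G_k$ be the pseudoinverse of
$\Pi_kS_k\Pi_k$ and put $A_k=S_kG_k$. Then $G_k=\Pi_kG_k\Pi_k$, and
\begin{equation}\label{eq:A}
 \Pi_kA_k=\Pi_k,\qquad A_k=A_k\Pi_k,\qquad
 A_k^\top A_k=G_k\preceq2^{k+2}\Pi_k .
\end{equation}
Set $A_0=A_{\kappa+1}=0$.

\paragraph{Step 2: the random vertex.}
For $x\in\mathbb C^F$, define
\[
 d_k(x)=\sum_{l<k}S_l(x-y),\qquad c(x)=\sum_{k=0}^\kappa A_kd_k(x).
\]
For $i\in P_k$, the number $c_i(x)$ is an affine function, with real
coefficients, of the coordinates in earlier pools. Sample the signs one
at a time, in the order of the pools. Give $x_i$ the conditional mean
$y_i-\bar c_i$, where $\bar c_i$ is $c_i(x)$ clipped to $[-1/2,1/2]$.
Let $\xi_i=x_i-y_i+\bar c_i$. These are martingale differences, and
each lies conditionally in an interval of length two.

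Let $\mathcal E$ be the event that $\|A_kS_{k-1}\xi\|_\infty\le1/4$ for
all $1\le k\le\kappa$. For $i\in P_k$, the $i$th coordinate of this
vector is $\ip{S_{k-1}G_ke_i}\xi$. On the range of $\Pi_k$, the matrix
$B_{k-1}$ acts as multiplication by $2^k$. So \eqref{eq:pools} and
\eqref{eq:A} give
\[
 |S_{k-1}G_ke_i|^2\le12\cdot2^{-k}\cdot4^{k+2}(\Pi_k)_{ii}\le192\tau .
\]
By \eqref{eq:tail} and a union bound over the coordinates,
$\mathcal E$ fails with probability at most $2^{-t-2}$ if $c_0$ is
small.

We claim that on $\mathcal E$ no clipping occurs, and
$A_kd_k=A_kS_{k-1}\xi$ for all $k\ge1$. There is no clipping in pool
$0$. If there is none before pool $k$, then
\[
 d_k=(d_{k-1}-A_{k-1}d_{k-1})+S_{k-1}\xi .
\]
The term in parentheses is zero for $k=1$. For $k\ge2$ it lies in the
kernel of $\Pi_{k-1}$ by \eqref{eq:A}, and hence in the kernel of
$A_k$. This gives the formula for $A_kd_k$, and so there is no clipping
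in pool $k$. Consequently, on $\mathcal E$,
\begin{equation}\label{eq:error}
 \|c(x)\|_\infty\le\frac14,\qquad
 x-y=\sum_{k=0}^\kappa(I-A_{k+1})S_k\xi .
\end{equation}

\paragraph{Step 3: the rounding error.}
Fix $w$ and put $\mu^2=w^\top B^{-1}w$. On $\mathcal E$ we have
$\ip w{x-y}=\sum_k\ip{S_ku_k}\xi$, where $u_k=(I-A_{k+1})^\top w$.
Fix $k$ and put $w'=(I-\Pi_{k+1})w$. By \eqref{eq:A},
\[
 u_k=w'-A_{k+1}^\top w' .
\]
The vector $w'$ lies in the eigenspaces where $B$, $B_k$ and $B_{k+1}$
agree. Hence $w'^\top B_k^{-1}w'=w'^\top B_{k+1}^{-1}w'\le\mu^2$. The
vector $A_{k+1}^\top w'$ is zero for $k=\kappa$. For $k<\kappa$ it lies
in the range of $\Pi_{k+1}$, and
\[
 |A_{k+1}^\top w'|^2\le\|A_{k+1}\|^2\,|S_{k+1}w'|^2
 \le2^{k+3}\cdot12\mu^2 .
\]
On that range $B_k$ acts as $2^{k+1}$. It follows that
$u_k^\top B_k^{-1}u_k\le49\mu^2$, and by \eqref{eq:pools},
\[
 \sum_k|S_ku_k|^2\le588(\kappa+1)\mu^2\le1176\,t\mu^2 .
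\]
Apply \eqref{eq:tail} with $s=3\sqrt t$. The sum
$\sum_k\ip{S_ku_k}\xi$ exceeds $103\,t\mu$ in absolute value with
probability at most $2e^{-9t/2}$. There are at most $n^3\le8^t$
vectors, so a union bound, including the failure of $\mathcal E$,
proves~(a).

\paragraph{Step 4: extending the density to complex arguments.}
Let $g$ ignore $T\in\cT$. Choose $T'\subseteq T\cap P_0$ of size
$s=t+2$. Write $x=(z,x')$, where $z$ consists of the coordinates in
$T'$. For $\zeta\in\mathbb C^{T'}$,
\[
 c(\zeta,x')=c(0,x')+\Gamma(\zeta),\qquad
 \Gamma(\zeta)=\sum_{a\in T'}\zeta_a\sum_{k=1}^\kappa A_ke_a .
\]
For fixed $a$, the vectors $A_ke_a$ have disjoint supports, and
$|A_ke_a|^2\le4\tau$ by \eqref{eq:A}. Thus, if all $|\zeta_a|\le5$ and
$c_0$ is small,
\begin{equation}\label{eq:gamma}
 |\Gamma(\zeta)|\le10s\sqrt{\kappa\tau}\le\frac18 .
\end{equation}
Let $\Omega$ be the set of sign vectors $x'$ with
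$\|c(0,x')\|_\infty\le3/8$. By \eqref{eq:error} and \eqref{eq:gamma},
$\Pr(x'\notin\Omega)\le2^{-t-2}$. For $x'\in\Omega$, no sign vector $z$
causes clipping. The probability of the vertex $(z,x')$ is then
$2^{-s}f(z,x')$, where
\[
 f(\zeta,x')=\prod_{a\in T'}(1+\zeta_ay_a)
 \prod_{i\notin T'}\frac{1+x_i\,(y_i-c_i(\zeta,x'))}2 .
\]

We claim that
\begin{equation}\label{eq:mass}
 \sum_{x'\in\Omega}|f(\zeta,x')|\le2^{s+1}
 \qquad\text{whenever all }|\zeta_a|\le5 .
\end{equation}
The first product has modulus at most $2^s$. To bound the second, note
that a complex number $p$ with $|\Re p|\le7/10$ satisfies
\[
 \frac{|1+p|+|1-p|}2\le1+\frac{(\Im p)^2}{2(1-(\Re p)^2)}
 \le1+(\Im p)^2 .
\]
Attach to the factor of coordinate $i$ the indicator of
$|c_i(0,x')|\le3/8$. This indicator depends only on earlier pools. When
it equals one, $p=y_i-c_i(\zeta,x')$ has $|\Re p|\le7/10$ and
$|\Im p|\le|\Gamma_i(\zeta)|$. The last bound does not depend on $x'$.
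Summing out the coordinates in the reverse order of the pools therefore
gives at most $\exp(|\Gamma(\zeta)|^2)\le2$. This
proves~\eqref{eq:mass}.

\paragraph{Step 5: the correlation with parity.}
Let $\partial f$ be the mixed derivative of $f$, taken once in each
variable of $T'$. Then
\[
 \sum_{z\in\{\pm1\}^{T'}}\chi(z)f(z,x')
 =\int_{[-1,1]^{T'}}\partial f(z,x')\,dz .
\]
By Cauchy's formula, $|\partial f(z,x')|$ is at most $4^{-s}$ times the
average of $|f(\zeta,x')|$ over the torus $|\zeta_a-z_a|=4$. On this
torus all $|\zeta_a|\le5$. So \eqref{eq:mass} gives
\[
 \sum_{x'\in\Omega}\Bigl|2^{-s}\sum_z\chi(z)f(z,x')\Bigr|
 \le4^{-s}2^{s+1}=2^{-t-1}.
\]
Since $g$ depends only on $x'$, we conclude that
$|\E\,\chi g|\le2^{-t-1}+2^{-t-2}$. This proves~(b).
\end{proof}

\section{Exceptional coordinates for arbitrary weights}\label{sec:exc}
This section combines the three tools into the only statement that
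Section~\ref{sec:circ} needs. Weight vectors with many separated scales
are handled by a random assignment, an idea of Yehuda and
Yehudayoff~\cite{YY}.

\begin{theorem}\label{thm:exc}
Let $|X|\le n$, let $t$ be an integer with $\log_2n\le t\le n^{1/3}$,
and put $\Lambda=n^\varepsilon t^3$. To every finite multiset $\cA$ of
vectors in $\R^X$ one can assign a set $D(\cA)\subseteq X$ with the
following properties.
\begin{enumerate}[label=(\alph*)]
\item $|D(\cA)|\le\Lambda|\cA|$.
\item If $\cA\subseteq\cA'$, then $D(\cA)\subseteq D(\cA')$.
\item Suppose that $|\cA|\le n^3$. Give each member $w$ of $\cA$ a
threshold $\theta_w$; copies of one vector may get different
thresholds. Let $\cT$ be a family of at most $n^2$ subsets of
$X\setminus D(\cA)$, each of size at least $40t$. Then there are fixed
signs $\sigma_w$ and a random $x\in\{\pm1\}^X$ such that, with
probability at least $1-2^{-t}$, every $w\in\cA$ satisfies
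\begin{equation}\label{eq:margin}
 \sgn(\ip wx-\theta_w)=\sigma_w,\qquad
 |\ip wx-\theta_w|\ge3\max_{i\notin D(\cA)}|w_i| .
\end{equation}
Moreover, $|\E\,\chi(x)g(x)|\le2^{-t}$ for every
$g\colon\{\pm1\}^X\to[-1,1]$ that ignores some member of $\cT$.
\end{enumerate}
An empty maximum is zero.
\end{theorem}
\begin{proof}
We replace each vector by logarithmically many rescaled pieces and
apply Proposition~\ref{prop:light} to the pieces.

\paragraph{Step 1: the set $D(\cA)$.}
Put $q=\lceil\log_2(2n^3)\rceil$. For $w\ne0$, let
$a_1=\|w\|_\infty$, and let $a_{k+1}$ be the largest nonzero value
$|w_i|$ that is at most $a_k/(8n)$. Stop when there is no such value,
or when $a_q$ has been defined. The $k$th \emph{piece} of $w$ is
obtained by setting to zero all entries of absolute value greater than
$a_k$, and then dividing by $a_k$. The zero vector has no pieces.

Let $\cU$ be the multiset of all pieces of all members of $\cA$. Apply
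Proposition~\ref{prop:light} with $\tau=n^{-\varepsilon/2}t^{-3}$,
which is at least $\eta=n^{-3}$. Put
\[
 F=F(\cU),\qquad D=D(\cA)=X\setminus F,\qquad B=B(\cU,F).
\]
Then $|D|\le8q|\cA|\tau^{-1}\log n\le\Lambda|\cA|$. The pieces of a
vector do not depend on the rest of the family, so (b) holds as well.

\paragraph{Step 2: three kinds of vectors.}
We turn to (c). If $w_F=0$, then \eqref{eq:margin} holds automatically
once the coordinates in $D$ are fixed. Otherwise put
$\ell_w=\|w_F\|_\infty$. Call $w$ \emph{shallow} if $\ell_w>a_k/(8n)$
for some defined $a_k$, and \emph{deep} if there is no such $k$.

Suppose that $w$ is deep. Then all of $a_1,\ldots,a_q$ are defined,
because $\ell_w$ is an admissible value at each step. Also
$\ell_w\le a_q/(8n)$. Choose one coordinate with $|w_i|=a_k$ for each
$k$. These $q$ coordinates lie in $D$, and their $2^q$ signed sums
differ pairwise by at least $a_q$. So for uniformly random signs $x_D$,
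\[
 \Pr\bigl(|\ip{w_D}{x_D}-\theta_w|\le a_q/4\bigr)\le2^{-q}.
\]
Since $|\cA|2^{-q}\le1/2$, we can fix $x_D$ so that this event occurs
for no deep vector. As $(n+3)\ell_w\le a_q/4$, every deep vector then
satisfies \eqref{eq:margin} for all $x_F$.

\paragraph{Step 3: a fractional point for the shallow vectors.}
Let $w$ be shallow, let $k$ be least with $\ell_w>a_k/(8n)$, and let
$u$ be the $k$th piece of $w$. The minimality of $k$ gives
$\ell_w\le a_k$, so $w_F=a_ku_F$. Some entry of $u_F$ exceeds $1/(8n)$
in absolute value. By \eqref{eq:entry},
$u_F^\top B^{-1}u_F\ge1/(64n^2\tau)\ge\eta$, and therefore
$1/(u_F^\top B^{-1}u_F)\le2\lambda_u$. Put
\[
 \mu_w=\sqrt{w_F^\top B^{-1}w_F},\qquad v_w=B^{-1/2}w_F/\mu_w .
\]
The $v_w$ are unit vectors. Different members of $\cA$ use different
members of $\cU$, so \eqref{eq:fixed} gives
\[
 \sum_{w\text{ shallow}}v_wv_w^\top\preceq
 2B^{-1/2}\Bigl(\sum_{u\in\cU}\lambda_uu_Fu_F^\top\Bigr)B^{-1/2}
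 \preceq2B\preceq nI .
\]

Apply Proposition~\ref{prop:bang} with $\varepsilon/5$ in place of
$\varepsilon$, with $M=2B$, with the test vectors $B^{-1/2}e_i$, and
with the offsets $(\theta_w-\ip{w_D}{x_D})/(110\,t\mu_w)$. Let $y'$ be
the resulting point, and put $y=110\,tB^{-1/2}y'$. Every shallow vector
satisfies
\[
 |\ip{w_F}y+\ip{w_D}{x_D}-\theta_w|\ge110\,t\mu_w ,
\]
and every $i\in F$ satisfies
$|y_i|\le220\,tn^{\varepsilon/5}\sqrt\tau\le1/5$.

\paragraph{Step 4: rounding.}
Draw $x_F$ by Proposition~\ref{prop:round}, applied to $B$, $y$, $\cT$
and the restrictions $w_F$ of the shallow vectors. With probability at
least $1-2^{-t}$, every shallow vector keeps the sign that it has at
$(x_D,y)$, and $|\ip wx-\theta_w|\ge7t\mu_w$. By \eqref{eq:entry},
$\ell_w\le\sqrt\tau\,\mu_w\le\mu_w$. This proves \eqref{eq:margin}.
Since $x_D$ is fixed, the correlation bound follows from
Proposition~\ref{prop:round}(b).
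\end{proof}

\section{Circuits for parity}\label{sec:circ}
This section proves Theorem~\ref{thm:main}.
Subsection~\ref{sec:restrict} removes the first layer while making
prescribed gates ignore prescribed variables.
Subsection~\ref{sec:assign} chooses these prescriptions, and
Subsection~\ref{sec:assembly} completes the proof. Throughout, $t$ and
$\Lambda$ are as in Theorem~\ref{thm:exc}. For a multiset of gates,
$D(\cdot)$ means the exceptional set of their weight vectors.

\subsection{Removing the first layer}\label{sec:restrict}
We call the elements of $[r]=\{1,\ldots,r\}$ \emph{slots}. Most slots
will receive a free variable.

\begin{lemma}\label{lem:restrict}
Consider a set of threshold gates on $N\le n$ variables, with at most
$W\le n^2$ wires in total. Let $1\le r\le N$, and let
$\cG_1,\ldots,\cG_r$ be sets of these gates. There are a set
$Y\subseteq[r]$ with
\begin{equation}\label{eq:lost}
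 r-|Y|\le\frac{r^2}N+\frac\Lambda N
 \Bigl(\frac{2r^2W}N+\sum_{s=1}^r|\cG_s|\Bigr)
\end{equation}
and a subcube whose free variables $i_s$ correspond bijectively to the
slots $s\in Y$, such that on this subcube:
\begin{enumerate}[label=(\alph*)]
\item every gate depends on at most one variable;
\item for each $s\in Y$, every gate of $\cG_s$ ignores $i_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
We sample the variables first and then decide which gates to make
constant. Monotonicity controls the dependence between the two choices.

\paragraph{Step 1: the gates to be made constant.}
Choose $i_1,\ldots,i_r$ independently and uniformly among the
variables. For a gate $g$, let $k_g$ be the number of slots $s$ such
that $g$ has a wire from $i_s$. Call $g$ \emph{marked} if $k_g\ge2$, or
if $k_g=1$ and $g\in\cG_s$ for the corresponding slot $s$. Let $\cK$
contain $k_g$ copies of each marked gate $g$. Then $|\cK|\le rW\le n^3$.
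Let $Y$ be the set of slots $s$ such that $i_s\notin D(\cK)$ and no
other slot chose the same variable.

\paragraph{Step 2: leaving out one slot.}
Fix $s$. Let $k_g^{(s)}$ be the number of slots $s'\ne s$ such that $g$
has a wire from $i_{s'}$. Let $\cA_s$ contain $2k_g^{(s)}$ copies of
every gate $g$, and one further copy if $g\in\cG_s$.

We have $\cK\subseteq\cA_s$. Indeed, if $k_g^{(s)}\ge1$, then
$2k_g^{(s)}\ge k_g^{(s)}+1\ge k_g$. If $g$ is marked and
$k_g^{(s)}=0$, then $k_g=1$ and $g\in\cG_s$.

The multiset $\cA_s$ is independent of $i_s$. By
Theorem~\ref{thm:exc}(a) and~(b),
\[
 \Pr(i_s\in D(\cK))\le\Pr(i_s\in D(\cA_s))=\frac{\E|D(\cA_s)|}N
 \le\frac\Lambda N\Bigl(\frac{2rW}N+|\cG_s|\Bigr).
\]
Another slot chooses $i_s$ with probability at most $r/N$. Summing over
$s$ shows that \eqref{eq:lost} holds in expectation. Fix a sample for
which it holds.

\paragraph{Step 3: the subcube.}
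Consider a marked gate with weights $w$ and threshold $\theta$. Put
$k=k_g$ and $\ell=\max_{i\notin D(\cK)}|w_i|$. Give its $k$ copies the
thresholds
\[
 \theta+2\ell\,(2j-k-1),\qquad j=1,\ldots,k .
\]
The closed intervals of radius $2\ell$ around these numbers cover
$[\theta-2k\ell,\theta+2k\ell]$. By Theorem~\ref{thm:exc}(c), with
$\cT$ empty, there is a vertex $x$ at which every marked gate with
$\ell>0$ satisfies $|\ip wx-\theta|>2k\ell$.

Leave the variables $i_s$ with $s\in Y$ free, and fix all others as in
$x$. A marked gate reads at most $k$ free variables, each with a weight
of absolute value at most $\ell$. It is therefore constant on the
subcube; this is also true when $\ell=0$. An unmarked gate reads at
most one free variable, and if that variable is $i_s$, then the gate is
not in $\cG_s$.
\end{proof}

\subsection{Assigning gates to slots}\label{sec:assign}
Each second-layer gate will be assigned to several slots. The next
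lemma ensures that losing up to half of the slots affects few gates.

\begin{lemma}\label{lem:assign}
Consider at most $W$ gates of total fan-in at most $W$, where $W\ge2$.
Let $32\log W\le\omega\le r$. One can assign to each gate $j$ a set
$T_j\subseteq[r]$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\sum_j|T_j|\cdot\operatorname{fanin}(j)\le2\omega W$;
\item for every $Z\subseteq[r]$ with $|Z|\ge r/2$, at most $64r/\omega$
gates have $|T_j\cap Z|<\omega/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each slot into each $T_j$ independently with probability
$\omega/r$. By Markov's inequality, (a) holds with probability at least
$1/2$. For fixed $Z$ and $j$, we have $|T_j\cap Z|<\omega/4$ with
probability at most $e^{-\omega/16}$. With $q=\lceil64r/\omega\rceil$,
the probability that (b) fails is therefore at most
\[
 2^rW^qe^{-q\omega/16}\le2^re^{-q\omega/32}\le(2e^{-2})^r<\frac12 .
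 \qedhere
\]
\end{proof}

\subsection{The lower bound at depth three}\label{sec:assembly}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct a distribution under which every input of the output gate
has negligible correlation with parity.

\paragraph{Step 1: parameters.}
Insert identity gates on the wires that skip layers. This at most
triples the number of wires and leaves the output weight unchanged.
Remove gates that have no path to the output. Let $W$ be the number of
wires of the resulting layered circuit. Then $W\ge n$.

Put $t=\lceil\log_2(nH)\rceil$ and $\Lambda=n^{\varepsilon/2}t^3$; we
use Theorem~\ref{thm:exc} with $\varepsilon/2$ in place of
$\varepsilon$. It suffices to derive a contradiction from
\begin{equation}\label{eq:few}
 W\le\frac{n^{3/2}}{600\,\Lambda^{3/2}} .
\end{equation}
Since $W\ge n$, this implies $\Lambda\le n^{1/3}$, so $t$ is in the
range of Theorem~\ref{thm:exc}. Set
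\[
 \omega=\lceil256\Lambda\rceil,\qquad r=\lceil\sqrt{n\omega}\,\rceil .
\]
Then $32\log W\le\omega\le r\le n$ and $\omega/4\ge40t$.

\paragraph{Step 2: the restriction.}
Assign sets $T_j$ to the second-layer gates by Lemma~\ref{lem:assign}.
Let $\cG_s$ consist of the first-layer gates that feed some
second-layer gate $j$ with $s\in T_j$. Then
$\sum_s|\cG_s|\le2\omega W$. Apply Lemma~\ref{lem:restrict} to the
first layer, with $N=n$. By \eqref{eq:lost}, \eqref{eq:few} and
$W\ge n$,
\[
 \frac{r-|Y|}r\le\frac rn+\frac{2\Lambda rW}{n^2}
   +\frac{2\Lambda\omega W}{rn}
 \le\frac{8\Lambda\sqrt\omega\,W}{n^{3/2}}\le\frac14 .
\]
Identify the free variables with the slots in $Y$. On the subcube, each
first-layer gate is a constant, a variable or a negated variable. So
each second-layer gate $j$ becomes a threshold gate $g_j$ on
$\{\pm1\}^Y$, and $g_j$ ignores $T_j\cap Y$. The circuit computes
$\chi$ or $-\chi$ on this cube.

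\paragraph{Step 3: the gates that lose their slots.}
Now use Theorem~\ref{thm:exc} with $X=Y$. For a set $\cJ$ of
second-layer gates, let $D(\cJ)\subseteq Y$ be the exceptional set of
the restricted gates $g_j$, $j\in\cJ$. Define $\cJ_0=\emptyset$ and
\[
 \cJ_{k+1}=\bigl\{j:\ |T_j\cap(Y\setminus D(\cJ_k))|<\omega/4\bigr\}.
\]
If $|\cJ_k|\le64r/\omega$, then $|D(\cJ_k)|\le r/4$, and so
$|Y\setminus D(\cJ_k)|\ge r/2$. Lemma~\ref{lem:assign}(b) then gives
$|\cJ_{k+1}|\le64r/\omega$. These bounds thus hold for all $k$. By
monotonicity, the sets $\cJ_k$ increase, so they stabilize at a set
$\cJ$.

Put $Z=Y\setminus D(\cJ)$. Then $|Z|\ge r/2\ge40t$. Every gate
$j\notin\cJ$ ignores $T_j\cap Z$, and this set has at least
$\omega/4\ge40t$ elements.

\paragraph{Step 4: the distribution.}
Apply Theorem~\ref{thm:exc}(c) to the gates in $\cJ$, with their own
thresholds. Let $\cT$ consist of $Z$ and the sets $T_j\cap Z$ for
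$j\notin\cJ$; there are at most $W+1\le n^2$ of these. The constant
function ignores $Z$. Hence the resulting random $x\in\{\pm1\}^Y$
satisfies
\[
 |\E\,\chi|\le2^{-t},\qquad
 |\E\,\chi g_j|\le2^{-t}\quad(j\notin\cJ).
\]
For $j\in\cJ$, the gate $g_j$ equals a fixed sign except with
probability $2^{-t}$. So $|\E\,\chi g_j|\le3\cdot2^{-t}$ for every
second-layer gate.

\paragraph{Step 5: the output gate.}
We finish with the discriminator argument of Hajnal et
al.~\cite{HMPST}. Write the output as $\sgn(\sum_jc_jg_j-\theta)$, with
integers $c_j$ and $\sum_j|c_j|=H$. The output is not constant, so we
may take $\theta\in\mathbb Z+\frac12$ with $|\theta|<H$. The product
$\chi\cdot(\sum_jc_jg_j-\theta)$ then has the same sign at every point
of the subcube, and its absolute value is at least $1/2$. Taking
expectations,
\[
 \frac12\le\sum_j|c_j|\,|\E\,\chi g_j|+|\theta|\,|\E\,\chi|
 \le4H2^{-t}\le\frac4n .
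\]
This is a contradiction.
\end{proof}

\subsection{Larger depths}
\begin{corollary}\label{cor:depth}
Fix $d\ge3$. Depth-$d$ threshold circuits of output weight
$2^{n^{o(1)}}$ that compute the parity of $n$ bits have at least
$n^{1+1/(3\cdot2^{d-3}-1)-o(1)}$ wires.
\end{corollary}
\begin{proof}
Make the circuit layered, which multiplies the number of wires by at
most $d$. Suppose that it then has at most $W=n^{1+\gamma}$ wires, for
a fixed $0<\gamma<1/(3\cdot2^{d-3}-1)$. Take $t=\lceil\log_2n\rceil$
and a small fixed $\varepsilon$, so that $\Lambda\le n^{2\varepsilon}$.

Consider a layered parity circuit with $N$ inputs, at most $W$ wires
and depth at least four. Apply Lemma~\ref{lem:restrict} to its first
layer, with all $\cG_s$ empty and $r=\lfloor N^2/(6\Lambda W)\rfloor$.
By \eqref{eq:lost}, at least $r/2$ variables remain free. Replacing the
first-layer gates by constants and literals removes a layer. It does
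not increase the number of wires or the output weight. After negating a
variable if necessary, the circuit again computes parity.

After $d-3$ such steps we have a depth-three circuit on
\[
 N\ge n^{1-(2^{d-3}-1)\gamma-O_d(\varepsilon)}
\]
inputs. For small $\varepsilon$ this is a positive power of $n$, as is
$r$ at every step. Theorem~\ref{thm:main} now gives
\[
 1+\gamma\ge\tfrac32\bigl(1-(2^{d-3}-1)\gamma\bigr)-O_d(\varepsilon),
\]
that is, $(3\cdot2^{d-3}-1)\gamma\ge1-O_d(\varepsilon)$. For small
$\varepsilon$ this contradicts the choice of $\gamma$.
\end{proof}

\section{Discussion}\label{sec:disc}
The two remarks in this section concern questions that remain open.
The proofs above do not depend on them.

\begin{remark}[Unrestricted output weights]
The output weight is used only in Step~5 of the proof of
Theorem~\ref{thm:main}. It could be unrestricted if the correlations in
Step~4 were exactly zero. However, Proposition~\ref{prop:round} cannot
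be made exact in general. Suppose that $T_1,\ldots,T_k$ are disjoint,
and that $\E\,\chi g=0$ whenever $g$ ignores one of them. Every
monomial of degree less than $k$ ignores one of these sets, so $\chi$
is orthogonal to all polynomials of degree less than $k$. Then
$\sum_ix_i$ takes at least $k+1$ values. Otherwise, by interpolation,
$\chi$ would agree with such a polynomial on the support of $x$. In
contrast, take $B=\frac\tau2(I+\mathbf1\mathbf1^\top)$ in
Proposition~\ref{prop:round}. Part~(a) confines $\sum_ix_i$ with high
probability to $O(t/\sqrt\tau)$ values, however large $k$ is. We do not
know whether $n^{3/2-o(1)}$ wires are needed for arbitrary output
weights.
\end{remark}

\begin{remark}[Depth four and beyond]
At depth four, the exponent for majority circuits now lies between
$6/5$ and $5/4$. In the proof of Corollary~\ref{cor:depth}, we bound
the number of wires after a restriction by the number before it. In the
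construction of~\cite{PS}, one can leave one variable free in each
block so that most first-layer gates become constant, and their
outgoing wires disappear. The hypothesis of Zhou and Li~\cite{ZL}
asks for a saving of this kind in every circuit. Our proof avoids the
need for it at depth three, but not at larger depths.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ALS} R.~Alweiss, Y.~P. Liu, and M.~Sawhney.
Discrepancy minimization via a self-balancing walk.
In \emph{Proc.\ 53rd STOC}, 2021.
\bibitem{Ball} K.~Ball.
The plank problem for symmetric bodies.
\emph{Invent.\ Math.} 104 (1991), 535--543.
\bibitem{Ban} W.~Banaszczyk.
Balancing vectors and Gaussian measures of $n$-dimensional convex bodies.
\emph{Random Structures Algorithms} 12 (1998), 351--360.
\bibitem{Bang} T.~Bang.
A solution of the ``plank problem''.
\emph{Proc.\ Amer.\ Math.\ Soc.} 2 (1951), 990--993.
\bibitem{BBL} P.~Beame, E.~Brisson, and R.~Ladner.
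The complexity of computing symmetric functions using threshold circuits.
\emph{Theoret.\ Comput.\ Sci.} 100 (1992), 253--265.
\bibitem{CT} L.~Chen and R.~Tell.
Bootstrapping results for threshold circuits ``just beyond'' known lower bounds.
In \emph{Proc.\ 51st STOC}, 2019.
\bibitem{Clarkson} K.~L. Clarkson.
Las Vegas algorithms for linear and integer programming when the dimension is small.
\emph{J.\ ACM} 42 (1995), 488--499.
\bibitem{HMPST} A.~Hajnal, W.~Maass, P.~Pudl\'ak, M.~Szegedy, and G.~Tur\'an.
Threshold circuits of bounded depth.
\emph{J.\ Comput.\ System Sci.} 46 (1993), 129--154.
\bibitem{IPS} R.~Impagliazzo, R.~Paturi, and M.~E. Saks.
Size--depth tradeoffs for threshold circuits.
\emph{SIAM J.\ Comput.} 26 (1997), 693--707.
\bibitem{Klein} O.~Klein.
Slicing all edges of an $n$-cube requires $n^{2/3}$ hyperplanes.
In \emph{Proc.\ 64th FOCS}, 2023.
\bibitem{MT} R.~A. Moser and G.~Tardos.
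A constructive proof of the general Lov\'asz local lemma.
\emph{J.\ ACM} 57 (2010), Article~11.
\bibitem{ONeil} P.~E. O'Neil.
Hyperplane cuts of an $n$-cube.
\emph{Discrete Math.} 1 (1971), 193--195.
\bibitem{PS} R.~Paturi and M.~E. Saks.
Approximating threshold circuits by rational functions.
\emph{Inform.\ and Comput.} 112 (1994), 257--272.
\bibitem{SX} L.~Sauermann and Z.~Xu.
Improved lower bound for hypercube edge slicing.
arXiv:2510.16592, 2025.
\bibitem{Tropp} J.~A. Tropp.
User-friendly tail bounds for sums of random matrices.
\emph{Found.\ Comput.\ Math.} 12 (2012), 389--434.
\bibitem{WZ} Y.~Wang and Z.~Zhang.
Hypercube edge slicing: an $n^{1-o(1)}$ lower bound.
arXiv:2612.20555, 2026.
\bibitem{Xie} X.~Xie.
Slicing the hypercube requires $n^{1-o(1)}$ hyperplanes.
arXiv:2612.14138, 2026. Section and lemma numbers refer to the earlier
version, \emph{Slicing the hypercube requires $n^{8/9}$ hyperplanes}.
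\bibitem{YY} G.~Yehuda and A.~Yehudayoff.
Slicing the hypercube is not easy.
arXiv:2102.05536, 2021.
\bibitem{ZL} H.~Zhou and J.~Li.
ScaleShift: base-two wire lower bounds for threshold circuits.
arXiv:2612.00239, 2026. Exponents and numbering refer to the version
titled \emph{Improved wire lower bounds for constant-depth threshold
circuits computing parity}.
\end{thebibliography}
\end{document}
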